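\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\old}{\operatorname{old}}
\newcommand{\est}{\operatorname{est}}
\newcommand{\tw}{\tilde w}

\title{Dynamic PageRank: Multiplicative Sampling\\ for Arbitrarily Long Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider PageRank in a graph undergoing edge insertions and deletions. Known dynamic algorithms follow random walks for about $1/\eps$ steps, where $\eps$ is the jumping probability, and their running times are polynomial in $1/\eps$. Our main result removes this dependence in undirected graphs. We give a fully dynamic data structure that, for any $\eps\ge 1/\operatorname{poly}(n)$ specified at query time, returns each vertex $v$ with probability $(1\pm\alpha)\pi_v$, where $\pi$ is the PageRank vector. Updates and queries take $n^{o(1)}$ amortized time for every $\alpha=n^{-o(1)}$, against an oblivious adversary.

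More generally, in any dynamic undirected graph with polynomially bounded weights, we sample the point at which a random walk is absorbed, with the same running time and with multiplicative error on every event of at least inverse polynomial probability. No assumption is made on expansion or on the length of the walk. This gives subpolynomial fully dynamic algorithms for hitting probabilities and for the entries of harmonic extensions. In directed graphs, by contrast, a polynomial dependence on $1/\eps$ is necessary under the OMv conjecture.
\end{abstract}

\section{Introduction}

The PageRank vector $\pi$ of a graph~\cite{BP98} is the distribution of the endpoint of a random walk that starts at a uniformly random vertex and stops before each step with probability $\eps$. If the walk starts at a given vertex $s$, we obtain the Personalized PageRank vector $\pi^s$. The parameter $\eps$, called the jumping probability, sets the scale at which the walk sees the graph. Detecting a cluster of conductance $\phi$, for example, calls for $\eps$ of order at most $\phi$, which may be polynomially small.

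The standard way to maintain PageRank under updates is to store random walks and repair them~\cite{BCG10}. Jayaram, \L\k{a}cki, Mitrovi\'c, Onak and Sankowski~\cite{JLMOS24} showed that in directed graphs an explicit multiplicative approximation requires $\Omega(n^{1-\delta})$ time per update for every $\delta>0$. For undirected graphs they obtained a $1+\alpha$ approximation with update time $O(\log^5 n/(\eps^2\alpha^2))$. They asked what can be achieved by giving up explicit maintenance, or by restricting the class of graphs.

Their undirected bound is polylogarithmic only if the walks are short, and it exceeds $n$ once $\eps<n^{-1/2}$. Even drawing a single sample from $\pi$ by simulation takes $1/\eps$ steps. This leads to a basic question about dynamic graphs: can one find out where a long random walk ends without paying for its length? We show that in undirected graphs one can, with multiplicative accuracy.

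\subsection{Our contributions}

Throughout, $c\ge1$ is an arbitrary constant, $\alpha\in[n^{-c},1/2]$, and edge weights lie in $[n^{-c},n^c]$. The graph starts with no edges, and the sequence of operations does not depend on the random choices of the algorithm. We write
\[
\tau(n,\alpha)=\exp\Big(O\Big(\sqrt{\log n\cdot\log\tfrac{\log n}{\alpha}}\Big)\Big).
\]
This is $\exp(O(\sqrt{\log n\log\log n}))$ for $\alpha=1/\operatorname{polylog} n$, and $n^{o(1)}$ for every $\alpha=n^{-o(1)}$.

\subsubsection{Undirected Graphs}

\begin{restatable}{theorem}{thmpr}\label{thm:pr}
There is a fully dynamic data structure for weighted undirected graphs with amortized update and query time $\tau(n,\alpha)$ that, given any $\eps\in[n^{-c},1/2]$, returns a random vertex $X$ with
\[
(1-\alpha)\pi_v\le\Pr[X=v]\le(1+\alpha)\pi_v\qquad\text{for all } v.
\]
Given also a vertex $s$, it returns $X$ with $|\Pr[X=v]-\pi^s_v|\le\alpha\pi^s_v+n^{-c}$ for all $v$.
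\end{restatable}

For $\eps>1/2$ one can simply simulate the walk. The probabilities are over all random choices of the data structure. Answers to different queries may be correlated, so independent samples require independent copies.

We derive \cref{thm:pr} from a result on arbitrary absorbing walks. A \emph{network} is a weighted undirected multigraph with a \emph{sink} $\bot$, in which each edge at $\bot$ has a \emph{label}. The random walk chooses incident edges in proportion to their weights and stops at $\bot$. Let $p(v,A)$ be the probability that the walk from $v$ enters $\bot$ along an edge whose label is in $A$. For instance, we can merge any set of absorbing vertices into $\bot$ and label edges by their former endpoints. Then $p(v,\cdot)$ is the harmonic measure of that set.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
There is a fully dynamic data structure for networks with $n$ vertices and at most $n^c$ edges, with amortized update and query time $\tau(n,\alpha)$, that, given a vertex $v\ne\bot$ connected to $\bot$, returns a random label $X$ with
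\[
\big|\Pr[X\in A]-p(v,A)\big|\le\alpha\,p(v,A)+n^{-c}\qquad\text{for every set $A$ of labels.}
\]
\end{restatable}

To our knowledge, no subpolynomial bound for general dynamic graphs was known even with a constant error in total variation. Averaging over copies turns samples into estimates. Below, $d(v)$ is the weighted degree of $v$.

\begin{restatable}{corollary}{corest}\label{cor:est}
The following queries can be answered with high probability in fully dynamic undirected graphs, in amortized time $\tau(n,\alpha)$ per operation.
\begin{enumerate}
\item[(a)] Given values in $[0,1]$ on the labels of a network, return their harmonic extension at $v$ within $\pm\alpha$. In particular, return $p(v,A)\pm\alpha$.
\item[(b)] Given $v$ and $\eps\in[n^{-c},1/2]$, return $\pi_v\pm\alpha\, d(v)/(n\,d_{\min})$, provided that $d_{\min}>0$.
\item[(c)] Given $s$ and $t$, return their effective resistance within a factor $1\pm\alpha$.
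\end{enumerate}
\end{restatable}

The estimates in (b) have $L_1$ error at most $\alpha d_{\rm avg}/d_{\min}$ and multiplicative error at most $\alpha d_{\max}/d_{\min}$. So they give an additive approximation of PageRank in subpolynomial time on all sparse unweighted graphs, and a multiplicative one on unweighted graphs of degree $n^{o(1)}$.

The proof of \cref{thm:main} repeatedly replaces the network by a sample of its Schur complement on a smaller set of vertices. The usual guarantee for such samples is spectral, and it is too weak here. Suppose that $s$ and $t$ are joined by a very heavy edge, and that $v$ has a single unit edge, to $s$. Moving this edge to $t$ changes the Laplacian by a factor $1+o(1)$, but the probability of hitting $s$ before $t$ drops from one to zero. We prove instead that sampling by effective resistance preserves the \emph{expectation} of every absorption probability multiplicatively (\cref{lem:sampling}). We then show how to maintain such a sample with few changes, although deletions increase the resistances (\cref{lem:phase}).

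\subsubsection{Directed Graphs}

A simple reduction shows that \cref{thm:pr} does not extend to directed graphs. There, simulating the walk is essentially optimal unless updates are slow.

\begin{restatable}{theorem}{thmlb}\label{thm:lb}
Assume the OMv conjecture and let $\delta>0$. For some $\eps=\Theta(n^{-2})$, no fully dynamic data structure for directed graphs samples from $\pi^s$ within total variation distance $1/10$ with amortized update time $O(\eps^{-1/2+\delta})$ and query time $O(\eps^{-1+\delta})$.
\end{restatable}

It remains open whether \cref{thm:main} holds with polylogarithmic time, or against an adaptive adversary.

\subsection{Related Work}

Dynamic PageRank has mostly been studied through stored walks~\cite{BCG10,JLMOS24} and local push~\cite{ZLG16}. Peng, Sachdeva, Yang and Zhao~\cite{PSYZ26}, building on~\cite{LS23}, use short walks to maintain effective resistances in unweighted expanders. \Cref{sec:tracker} adapts this idea to graphs that are expanders only when their weights are ignored.

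Durfee, Gao, Goranci and Peng~\cite{DGGP19} introduced dynamic Schur complements built from walks stopped at random terminals. We use this representation, and we generate a walk one new edge at a time in the manner of~\cite{GLP21}. Chen et al.~\cite{CGHPS20} applied the construction recursively to obtain $n^{2/3+o(1)}$ time for fully dynamic effective resistances.

The closest work is that of Goranci, Kyng, Probst Gutenberg, Zhao and Z\"ocklein~\cite{GKPZZ26}. They achieve subpolynomial time for energies of sparse demands under insertions only, and leave deletions open. (\Cref{cor:est}(c) covers deletions for effective resistances.) They make terminal insertions cheap by adding auxiliary terminals, using Foster's identity, a symmetry argument, and batches of geometrically growing size. \Cref{sec:load} uses these same ideas, with a different selection rule and a bound that also accounts for deletions. The guarantees in~\cite{DGGP19,CGHPS20,GKPZZ26} are spectral.

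Sampling by effective resistance is due to Spielman and Srivastava~\cite{SS11}. Our analysis of it uses logarithmic test functions, which go back to Moser~\cite{Mos61}. It is related to the entropy method for harmonic functions~\cite{BDKY15} and to the localization of electrical flows~\cite{SRS18}.

\subsection{Impossibility of Explicit Maintenance}

Some form of implicit access is necessary in \cref{thm:pr}. Take a clique and a path, each on $n/2$ vertices, and let $\eps=n^{-10}$. The path has total PageRank $1/2$, spread almost evenly. After one edge joins it to the clique, its total PageRank is $O(1/n)$. Inserting and deleting this edge forces $\Omega(n)$ changes per update in any explicit vector with $L_1$ error $1/100$.

\subsection{Organization of the Paper}

\Cref{sec:prelim} fixes notation and \cref{sec:lb} proves the lower bound. \Cref{sec:sampling} analyzes edge sampling, and \cref{sec:tracker} tracks resistances under deletions. \Cref{sec:phase} combines them to shrink a dynamic network, and \cref{sec:final} applies this step recursively.

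\section{Preliminaries}\label{sec:prelim}

We count arithmetic operations on real numbers and assume access to uniform random reals. Networks have no self-loops, which would not affect $p$. We write $w(e)$ for weights, and $L_N$ and $R_N(x,y)$ for the Laplacian and the effective resistances of $N$.

\paragraph{Harmonic functions.}
Orient the edges arbitrarily. For $e=xy$ let $\nabla f(e)=f(x)-f(y)$, and let $\cE_N(f,f')=\sum_e w(e)\nabla f(e)\nabla f'(e)$. Given a set $A$ of labels, regard $\bot$ as two vertices, one of which receives the edges with labels in $A$. Let $h$ be $1$ at this vertex, $0$ at the other, and $p_N(\cdot,A)$ elsewhere. A function is \emph{grounded} if it vanishes on both. Since $h$ is harmonic off the sink, $\cE_N(h,f)=0$ for all grounded $f$.

Let $N'$ be a network on the same vertices, all of which are connected to $\bot$ in $N'$. Its \emph{Green function} with pole $v$ is the grounded function $g$ such that $\cE_{N'}(g,f)=f(v)$ for all grounded $f$. It satisfies $0\le g\le g(v)=R_{N'}(v,\bot)$. Taking $f=p_{N'}(\cdot,A)-h$ gives
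\begin{equation}\label{eq:identity}
p_{N'}(v,A)-p_N(v,A)=\cE_N(g,h)-\cE_{N'}(g,h).
\end{equation}
In particular, if $N'$ is obtained from $N$ by adding edges of total weight $\sigma$, then
\begin{equation}\label{eq:perturb}
|p_{N'}(v,A)-p_N(v,A)|\le\sigma R_{N'}(v,\bot).
\end{equation}

\paragraph{Excursions.}
Let $C\ni\bot$ be a set of \emph{terminals}. An \emph{excursion} is a walk $\omega=(x_0,e_1,x_1,\dots,e_j,x_j)$ whose ends are distinct terminals and whose inner vertices are not terminals. Its mass is
\[
\mu(\omega)=\frac{w(e_1)\cdots w(e_j)}{d(x_1)\cdots d(x_{j-1})}.
\]
The Schur complement of $N$ on $C$ has an edge $x_0x_j$ of weight $\mu(\omega)/2$ for each excursion, where $\omega$ and its reversal are counted separately (see, e.g., \cite{DGGP19}). If this edge is at $\bot$, it takes the label of the edge of $\omega$ at $\bot$. The Schur complement preserves resistances between terminals, and its Laplacian is at most $L_N$ in the semidefinite order. Its random walk is the walk in $N$ observed when it moves to a different terminal, so it also preserves $p(v,A)$ for $v\in C$.

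\paragraph{Parameters.}
In \cref{sec:tracker,sec:phase} we have an edge bound $m$, weights in $[1/W,W]$, an additive error $\xi\in(0,1)$, and two further parameters $\kappa$ and $k$. We assume that $\kappa$ exceeds a large constant and that
\begin{equation}\label{eq:params}
\kappa\ge\log_2(mW/\xi),\qquad k\ge\kappa^{c_0},\qquad m\ge k^{c_0},
\end{equation}
for a sufficiently large absolute constant $c_0$. A probability is \emph{negligible} if it is at most $2^{-c_1\kappa}$, where we may choose the constant $c_1$ as large as we like. We use the following result on decremental expander decompositions, which improves on~\cite{HKPW23}.

\begin{proposition}[Sulser and Probst Gutenberg \cite{SP24}]\label{prop:expander}
Given an unweighted graph with at most $m$ edges that undergoes at most $m/k$ deletions, one can maintain a growing set of at most $\kappa^{O(1)}m/k$ \emph{cut edges} such that, initially and after each deletion, every component of the graph without the cut edges has conductance at least $1/k$. The total time is $mk^{O(1)}$ and the failure probability is negligible.
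\end{proposition}

This is Theorem~1.2 of~\cite{SP24}, together with the refinement property stated after it, for $\phi=\kappa^{O(1)}/k$. We subdivide parallel edges, pad the graph with isolated edges, and orient every edge both ways. That algorithm uses randomness only in a subroutine that finds a sparse cut or certifies expansion. Repeating the subroutine $O(\kappa)$ times makes failure negligible at the cost of $\kappa^{O(1)}$ factors.

\section{Lower Bound for Directed Graphs}\label{sec:lb}

\thmlb*

\begin{proof}
Given a $q\times q$ Boolean matrix $M$ and then $q$ pairs of Boolean vectors $(x,y)$ online, the OMv conjecture rules out computing all Boolean products $x^\top My$ in time $q^{3-\Omega(1)}$ with error probability $1/3$~\cite{HKNS15}. Create vertices $s,t,a_1,\dots,a_q,b_1,\dots,b_q$. Add the edges $a_i\to b_j$ with $M_{ij}=1$, an edge from every $a_i$ and $b_j$ to $s$, and self-loops at $s$ and $t$. For a pair $(x,y)$, temporarily insert $s\to a_i$ when $x_i=1$ and $b_j\to t$ when $y_j=1$.

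If $x^\top My=0$, then $t$ is unreachable from $s$. Otherwise a walk from $s$ reaches $t$ or returns to $s$ within three steps, and it reaches $t$ with probability at least $1/(2(q+1)^2)$. Its expected hitting time is at most $6(q+1)^2$, so $\pi^s_t\ge 9/10$ for $\eps=1/(60(q+1)^2)$. Thus $O(\log q)$ copies of the data structure determine all products. Each copy receives $O(q^2)$ updates and $q$ queries, for a total time of $O(q^{3-2\delta}\log q)$.
\end{proof}

\section{Sampling Edges Preserves Absorption Probabilities}\label{sec:sampling}

In a sampled network, a small absorption probability need not be concentrated, because the edges responsible for it may all be missed. Nevertheless, its expectation is nearly correct.

\begin{lemma}\label{lem:sampling}
Let $Z\ge3$, and let $S$ be a network with at most $Z$ vertices and total weight at most $Z$, whose edges are divided into \emph{fixed} and \emph{sampled} ones. Suppose that every vertex other than $\bot$ has a fixed edge to $\bot$ of weight at least $1/Z$, and that each sampled edge $e=xy$ has a number $\rho_e\ge R_S(x,y)$. Let $H$ consist of the fixed edges and, independently for each sampled edge $e$, a $\mathrm{Poisson}(K\rho_ew(e))$ number of copies of $e$ of weight $a_e=1/(K\rho_e)$. If $K\ge200\ln^2Z$, then for all $v$ and $A$,
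\[
\big|\E\,p_H(v,A)-p_S(v,A)\big|\le O\!\left(\frac{\ln^2Z}{K}\right)\left(p_S(v,A)+\frac1Z\right).
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\ln Z$ and $u=h+1/Z$, where $h=p_S(\cdot,A)$. Let $g$ be the Green function of $H$ with pole $v$, so $0\le g\le Z$, and put $G=g+Z^{-2}$. Let $\tw(e)$ be the total weight of $e$ in $H$. Sums below run over the edges $e=xy$ of $S$, and subscripts denote values at vertices. Define
\begin{gather*}
X=\E\sum\tw\,|\nabla u|\,|\nabla g|,\qquad \Delta=\frac{2X+u_v}{K},\\
Y=\E\sum\tw\,(G_x+G_y)(\nabla\sqrt u)^2,\qquad T=\E\sum\tw\,(u_x+u_y)(\nabla\sqrt G)^2 .
\end{gather*}
These quantities are finite. We show that the bias is at most $\Delta$ and that $X=O(\Lambda^2u_v)$.

\textbf{Adding one copy.}
Let $g^e$ be the Green function after one more copy of $e$ is added to $H$. For a fixed edge, set $g^e=g$ and $a_e=0$. A Poisson variable $P$ satisfies $\E[P\,\Phi(P)]=\E P\cdot\E\,\Phi(P+1)$, and hence
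\begin{equation}\label{eq:mecke}
\E[\tw(e)\Phi(g)]=w(e)\,\E\,\Phi(g^e)
\end{equation}
for every bounded function $\Phi$. Let $z$ be the grounded potential of a unit current from $x$ to $y$ in $H$. Then $g^e=g-a_e\nabla g^e(e)\,z$, and $z_x\ge0\ge z_y$ by the maximum principle. Therefore
\begin{equation}\label{eq:sm}
\nabla g(e)=(1+a_eR_H(x,y))\,\nabla g^e(e),\qquad \max(g^e_x,g^e_y)\le\max(g_x,g_y).
\end{equation}

Each copy has Laplacian at most $L_S/K$. By the matrix Chernoff bound~\cite{Tro12}, we have $L_H\succeq L_S/2$ except with probability $Ze^{-K/8}$. (Write each Poisson variable as a limit of Bernoulli sums, and split the fixed edges into small pieces.) In that case $a_eR_H(x,y)\le2/K$ for all $e$. In every case $|\nabla g(e)-\nabla g^e(e)|\le Z$. So for every deterministic $f$ with $|\nabla f|\le|\nabla u|$ on all edges, \eqref{eq:mecke} and \eqref{eq:sm} give
\begin{equation}\label{eq:bias}
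\big|\E[\cE_S(g,f)-\cE_H(g,f)]\big|\le\frac2K\sum w\,|\nabla u|\,\E|\nabla g^e(e)|+Z^3e^{-K/8}=\frac{2X}K+Z^3e^{-K/8}\le\Delta .
\end{equation}
By \eqref{eq:identity}, the choice $f=h$ shows that the bias is at most $\Delta$.

\textbf{Analyzing $Y$.}
Let $f=\beta_0+\beta_1u-u\ln u$, with the constants chosen so that $f$ vanishes when $u=1/Z$ and when $u=1+1/Z$. Then $f$ is grounded. Its derivative in $u$ vanishes somewhere between these values, so it is bounded by $\ln(1+Z)\le2\Lambda$. Thus $f_v\le2\Lambda u_v$ and $|\nabla f|\le2\Lambda|\nabla u|$. Since $u$ is harmonic in $S$, at each vertex $x$ outside the sink we have
\[
(L_Sf)_x=\sum_{e=xy}w(e)\Big(u_y\ln\frac{u_y}{u_x}-u_y+u_x\Big)\ge\sum_{e=xy}w(e)\big(\sqrt{u_y}-\sqrt{u_x}\big)^2 .
\]
Multiply by $g_x$ and sum over $x$. Using $\cE_H(g,f)=f_v$ and \eqref{eq:bias}, we get
\[
\E\sum w\,(g_x+g_y)(\nabla\sqrt u)^2\le\E\,\cE_S(g,f)\le2\Lambda(u_v+\Delta).
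\]
By \eqref{eq:mecke} and \eqref{eq:sm}, replacing $w$ by $\tw$ at most doubles the left side. Replacing $g$ by $G$ adds at most $2/Z\le2u_v$. Hence $Y\le6\Lambda(u_v+\Delta)$.

\textbf{Analyzing $T$.}
Let $\varphi=\ln(Z^2G)\in[0,4\Lambda]$. The function $u\varphi$ is grounded, so
\[
u_v\varphi_v=\cE_H(g,u\varphi)=\sum\tw\,\nabla g\Big(\frac{u_x+u_y}2\nabla\varphi+\frac{\varphi_x+\varphi_y}2\nabla u\Big).
\]
The inequality $(a-b)(\ln a-\ln b)\ge4(\sqrt a-\sqrt b)^2$ gives $\nabla g\,\nabla\varphi\ge4(\nabla\sqrt G)^2$. Rearranging and taking expectations, we obtain $T\le2\Lambda(u_v+X)$.

\textbf{Combining the bounds.}
We have $|a-b|\le|\sqrt a-\sqrt b|\sqrt{2(a+b)}$. Applying this to $u$ and to $G$, and then using Cauchy--Schwarz,
\[
X\le2\sqrt{YT}\le4\Lambda Y+\frac T{4\Lambda}\le24\Lambda^2\Big(u_v+\frac{2X+u_v}K\Big)+\frac{u_v+X}2 .
\]
The coefficient of $X$ on the right is at most $3/4$. So $X=O(\Lambda^2u_v)$ and $\Delta=O(\Lambda^2u_v/K)$.
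\end{proof}

\section{Tracking Resistances by Maintaining Random Walks}\label{sec:tracker}

A deletion can increase the resistance of pairs far away from it, and we must find these pairs. After an expander decomposition this becomes a local task, which we solve with PageRank walks.

\begin{lemma}\label{lem:tracker}
Let $F$ be a graph with at most $m$ edges, all of weight at least $1$, that undergoes an oblivious sequence of batches of deletions. Suppose that initially and after each batch, every component has conductance at least $1/k$ when weights are ignored. Let $1\ge\eta\ge k^{-O(1)}$. There is a randomized algorithm that defines non-decreasing values $r(x,y)$ such that, except with negligible probability, each value changes $k^{O(1)}$ times and
\[
R_F(x,y)+\eta\le r(x,y)\le R_F(x,y)+2\eta
\]
whenever $x\ne y$ are connected. On that event, it maintains the values of any given list of pairs explicitly, using $k^{O(1)}$ time per pair and $mk^{O(1)}$ further expected time. The values and the further time do not depend on the list.
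\end{lemma}

\begin{proof}
Put $R_0=4k^2$, $\beta=\eta/k^4$, $U=R_0^2/(\beta\eta^4)$ and $\lambda=\beta/U$. Let $\hat F$ be $F$ with all weights capped at $U$ and isolated vertices dropped. Let $\hat d$ be its weighted degrees, and let $\Gamma=(L_{\hat F}+\lambda\operatorname{diag}\hat d)^{-1}$. We first show that
\[
R^*:=\Gamma_{xx}+\Gamma_{yy}-2\Gamma_{xy}=R_F(x,y)\pm8\eta .
\]

\textbf{Lower bound on $R^*$.}
By Cheeger's inequality, any function $z$ on the component of $x$ can be shifted so that $\sum_a\deg(a)z_a^2\le2k^2\cE_{\hat F}(z,z)$, where $\deg$ counts edges. Hence $\hat R:=R_{\hat F}(x,y)\le R_0$, and $\lambda\sum_a\hat d(a)z_a^2\le2k^2\beta\,\cE_{\hat F}(z,z)$. Since
\[
R^*=\max_z\Big\{2(z_x-z_y)-\cE_{\hat F}(z,z)-\lambda\sum_a\hat d(a)z_a^2\Big\},
\]
we get $R_0\ge R^*\ge\hat R/(1+2k^2\beta)\ge\hat R-8\eta\ge R_F(x,y)-8\eta$.

\textbf{Upper bound on $R^*$.}
The maximizer $z$ satisfies $\cE_{\hat F}(z,z)+\lambda\sum_a\hat d(a)z_a^2=z_x-z_y=R^*$. So at most $R_0/(\beta\eta^2)$ capped edges have an endpoint with $|z|>\eta$. By Cauchy--Schwarz, the sum of $|\nabla z|$ over these edges is at most $\sqrt{R_0^2/(\beta\eta^2U)}=\eta$. Let $J$ be the union of $[-\eta,\eta]$ and the intervals spanned by $z$ on these edges. It has measure at most $3\eta$. Put $z'_a=\int_0^{z_a}\mathbf 1[t\notin J]\,dt$. Then $\nabla z'=0$ on every capped edge, so $\cE_F(z',z')\le R^*$, while $z'_x-z'_y\ge R^*-3\eta$. It follows that $R_F(x,y)\ge R^*-6\eta$.

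\textbf{Maintaining $R^*$.}
The number $\lambda\Gamma_{xy}\hat d(y)$ is the Personalized PageRank $\pi^x_y$ in $\hat F$ for the jumping probability $\lambda/(1+\lambda)$. We keep $B=O(\kappa/(\lambda\eta)^2)$ such walks from each vertex. Except with negligible probability, they have length $O(\kappa/\lambda)$ and their endpoints give estimates of all entries of $\Gamma$ within $\pm\eta$ at all times.

On a deletion we resample each affected walk from its first use of the deleted edge, keeping its length, as in~\cite[Lemma~4.1]{JLMOS24}. This preserves the distribution also with weights, since a step that chose the deleted edge is redrawn from the new step distribution. Walks from isolated vertices are discarded. As $\hat d\ge1$ is stationary, an edge is used at any given step by at most $2BU$ walks in expectation. So a deletion takes $k^{O(1)}$ expected time.

For each $y$ we store the estimate of $\Gamma_{yy}$ and the number $1/\hat d(y)$. We refresh them only when they drift by more than $3\eta$ and $\lambda\eta$, respectively. Both $\Gamma_{yy}\le1/\lambda$ and $1/\hat d(y)\le1$ are non-decreasing, so there are $k^{O(1)}$ refreshes per vertex. We estimate $R^*$ from the stored numbers and the fraction of walks from $x$ that end at $y$. A listed pair is recomputed when one of its stored numbers is refreshed or when this fraction changes. Each resampled walk changes two fractions.

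The estimates have error $O(\eta)$, and so do their running maxima, because $R_F$ is non-decreasing. Run the above with $\eta$ reduced by a constant factor, round the running maximum to a multiple of the reduced value, and add $3\eta/2$. The result is bounded by $O(1/\lambda)$, so it changes $k^{O(1)}$ times.
\end{proof}

\section{Shrinking a Dynamic Network}\label{sec:phase}

This section proves the step that we apply recursively. We reserve a label \textsf{fail}, which the sets $A$ never contain.

\begin{lemma}\label{lem:phase}
Assume \eqref{eq:params}. Consider a network $N$ with at most $m$ edges, followed by an oblivious sequence of at most $m/k$ insertions, deletions and queries. There is an online algorithm that runs in time $mk^{c_0}$ and emits at most $\kappa^{c_0}m/k$ operations on an initially empty network $H$. The weights of $H$ lie in $[1/W',W']$, where $W'=W(m/\xi)^{c_0}$. The algorithm forwards each query to $H$ unless it has \emph{given up}. For every query $v$ and every $A$, at the time of the query,
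\[
\E\big[p_H(v,A)\,\mathbf 1[\text{not given up}]\big]=(1\pm O(1/\kappa))\,p(v,A)\pm O(\xi).
\]
\end{lemma}

The algorithm gives up when it would exceed its bound on the time, the number of operations, or the weights. Until the end of the section we analyze the run that never gives up. We use the parameters
\[
\ell=\Theta(\kappa k),\qquad\eta=\frac1{k\ell},\qquad K=\kappa^3,\qquad D=\kappa^4,\qquad\theta=\frac\xi{m^2W},
\]
with a large constant in $\ell$. The notation $w$, $d$ and $\mu$ refers to the initial network $N$. At most $5m$ vertices ever appear.

\subsection{Terminals and Resistance Bounds}

For each integer $i$ with $1/(2W)<2^i\le W$, let $F_i$ initially consist of the edges of $N$ of weight at least $2^i$. There are $I\le3\kappa$ such graphs. We apply \cref{prop:expander} to each of them, and remove an edge from $F_i$ when it is deleted or becomes a cut edge of $F_i$. Inserted edges never enter $F_i$. An edge of $N$ is \emph{retired} once it has been removed from some $F_i$. We apply \cref{lem:tracker} to each $F_i$, with weights scaled by $2^{-i}$.

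The terminal set $C$ only grows. Each operation is processed as follows.
\begin{enumerate}
\item Add to $C$ the queried vertex or the endpoints of the updated edge, and the endpoints of all new cut edges.
\item Remove the deleted edge and the new cut edges from the graphs $F_i$, and update the values $r$.
\item Add further terminals by the procedure of \cref{sec:load}.
\item Bring $H$ up to date as described in \cref{sec:probes}, and forward the query, if there is one.
\end{enumerate}
The initialization performs the same steps for the initial cut edges, starting from $C=\emptyset$. In its first step it also adds $\bot$, the endpoints of a random edge set that contains each edge independently with probability $1/k$, and the \emph{busy} vertices defined in \cref{sec:load}. Note that a non-terminal has the same edges in the current network as in $N$.

A \emph{change} is the addition of one terminal or the removal of one edge from one $F_i$. A subscript $t$ refers to a moment between changes. A walk in $N$ is \emph{live} if it has at most $\ell$ distinct edges and none of them is retired. Its \emph{class} is $i$ if its lightest edge has weight in $[2^i,2^{i+1})$. A live walk $\omega$ of class $i$ lies in $F_i$. Let $\rho_t(\omega)\le\ell2^{-i}$ be the resistance between its ends in $F_i$ at moment $t$. This is non-decreasing in $t$. After step~2 it is at least the resistance in the current network, and \cref{lem:tracker} supplies an estimate
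\begin{equation}\label{eq:r}
\rho_t(\omega)+\eta2^{-i}\le r_t(\omega)\le\rho_t(\omega)+2\eta2^{-i}.
\end{equation}

The next lemma says that each change, whether a new terminal or a removed edge, creates little leverage.

\begin{lemma}\label{lem:foster}
Suppose that there are $b$ changes between moments $s\le t$, and that $\bot\in C_t$. Summing over the live excursions at moment $t$,
\[
\sum_\omega\mu(\omega)\big(\rho_t(\omega)-\rho_s(\omega)\mathbf 1[\omega\text{ has an end in }C_s]\big)\le2Ib .
\]
\end{lemma}

\begin{proof}
Fix a class $i$ and let $L$ be the Laplacian of $F_i$ at moment $t$. Degrees in $F_i$ are at most those in $N$, so an excursion of class $i$ has mass at least $\mu(\omega)$ in $F_i$. Let $M$ be the Laplacian of any set of live excursions of class $i$, viewed as edges of weight $\mu/2$. Then $M\preceq L$, and their sum of $\mu\rho_t$ is $2\operatorname{tr}(ML^+)$.

For the excursions with no end in $C_s$, the rank of $M$ is at most $|C_t\setminus C_s|$. So they contribute at most $2|C_t\setminus C_s|$.

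For the others, remove the edges of $F_i$ one at a time. Removing a bridge does not affect pairs that remain connected. Removing any other edge gives a Laplacian $L'\succeq L\succeq M$, and increases the pseudoinverse by a matrix $zz^\top\preceq L'^+$. This increases the sum of $\mu\rho$ by $2z^\top Mz\le2z^\top L'z\le2$. Summing over the classes finishes the proof.
\end{proof}

\subsection{Sampling Excursions}\label{sec:probes}

A \emph{probe} at an oriented edge $e=(a,b)$ of $N$ consists of two independent random walks in $N$, one from $a$ and one from $b$. Each stops when it reaches $\bot$, has used $\ell$ distinct edges, or can reach no new edge. We record only the order in which edges are first traversed. The next new edge can be sampled in time $k^{O(1)}$, by solving a linear system on the visited vertices and using prefix sums of the weights at each vertex. A probe has at most $2\ell+2$ vertices.

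Given a terminal set, cut both walks at their first terminals. The reversed first walk, the edge $e$ and the second walk together form a walk $\omega$. The probe \emph{represents} $\omega$ if $\omega$ is a live excursion, $e$ is its lightest edge (with ties broken by a fixed order), and the cut first walk does not use $e$. These conditions, and the ends and label of $\omega$, can be read from the recorded data.

A live excursion $\omega$ can be represented only at the first traversal $e_\omega$ of its lightest edge. A probe at $e_\omega$ represents it with probability exactly $\mu(\omega)/w(e_\omega)$. As terminals are added, one probe represents at most $2\ell+2$ different excursions.

At initialization we generate a $\mathrm{Poisson}(4K\ell)$ number of probes at each oriented edge, each with a uniform mark in $[0,1]$. Let $\hat r_t(\omega)\le4\ell2^{-i}$ be $r_t(\omega)$ rounded up to a power of two. The network $H$ consists of
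\begin{itemize}
\item all inserted edges and all retired edges that are in the current network;
\item an edge of weight $\theta$ and label \textsf{fail} from every other terminal to $\bot$;
\item for every probe that represents some $\omega$ and has mark at most $\hat r_t(\omega)w(e_\omega)/(8\ell)\le1$, an edge of weight $1/(K\hat r_t(\omega))$ with the ends and label of $\omega$.
\end{itemize}
Let $\mathcal R$ denote all random choices other than these probes and their marks. The terminals, the graphs $F_i$ and the values $r$ will depend only on $\mathcal R$. Hence, given $\mathcal R$, the numbers of edges that the live excursions $\omega$ contribute to $H$ are independent Poisson variables with means $K\hat r_t(\omega)\mu(\omega)/2$.

\subsection{Choosing Additional Terminals}\label{sec:load}

For $v\notin C_t$, let $\Omega_t(v)$ be the set of live excursions for the terminal set $C_t\cup\{v\}$ that end at $v$. The cost of making $v$ a terminal is governed by
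\[
\load_t(v)=\sum_{\omega\in\Omega_t(v)}\mu(\omega)\rho_t(\omega).
\]
We keep all loads below $\kappa^{O(1)}$ by \emph{promoting} some vertices to terminals.

\paragraph{Estimating loads.}
At each oriented edge we generate a further $\mathrm{Poisson}(2\ell(2\ell+2))$ number of probes, called \emph{scouts}. Each scout picks a uniform index $j\le2\ell+2$ and is \emph{owned} by its $j$-th vertex, if it has one. The scouts owned by different vertices form independent Poisson processes. A vertex is \emph{busy} if it owns more than $k\ell^2$ scouts. There are $O(m/k)$ busy vertices in expectation.

Let $\est_t(v)$ be the sum of $w(e_\omega)r_t(\omega)/(2\ell)$ over the scouts owned by $v$ that represent some $\omega\in\Omega_t(v)$ for the terminal set $C_t\cup\{v\}$.

\paragraph{The procedure.}
We keep a stack of positive integers across operations. Step~3 sets $b$ to the number of changes since the last push, and repeats the following \emph{sweep} while $b>0$.
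\begin{enumerate}
\item[(i)] While the top entry exists and is at most $2b$, pop it and add it to $b$. Then push $b$. Let $j$ be the height of the stack.
\item[(ii)] Let $Q$ be the set of non-terminals. For $p=2^{-q_0},2^{-q_0+1},\dots,1$, where $q_0=\Theta(\kappa)$, perform a round: discard from $Q$ every $v$ with $\est(v)\le(j-\frac14)D$, and then move each vertex of $Q$ to $C$ independently with probability $p$.
\item[(iii)] Set $b$ to the number of vertices promoted in (ii).
\end{enumerate}
Let $t_j$ be the moment when the current $j$-th entry was pushed, and let $t_0$ be the very beginning. The $j$-th entry counts the changes between $t_{j-1}$ and $t_j$. There are at most $(I+5)m$ changes in all, and each entry is more than twice the one above it. So the height is $O(\kappa)$. A popped entry becomes part of an entry at least $3/2$ times as large, so each change is counted in $O(\kappa)$ pushes.

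\begin{lemma}\label{lem:tests}
Except with negligible probability, in every round of a sweep at height $j$, each discarded vertex has load at most $jD$, and each vertex that is not discarded from $Q$ has load more than $(j-\frac12)D$.
\end{lemma}

\begin{proof}
The scouts of $v$ influence the terminal set only by making $v$ a terminal. Consider the run with the same random choices in which $v$ is never declared busy or promoted. It is independent of the scouts of $v$, and it agrees with the real run as long as $v$ is not a terminal there.

Fix a round of this run, and replace $r$ by $\rho$ in the definition of $\est(v)$. The result is a sum over a Poisson process, with terms in $[0,1]$ and mean $\load(v)$. By a Chernoff bound and $j=O(\kappa)$, the following fails with probability $e^{-\Omega(D/\kappa)}$: the sum exceeds $(j-\frac14)D$ if the load exceeds $jD$, and it is at most $(j-\frac14)D-2$ if the load is at most $(j-\frac12)D$. If $v$ is not busy, then by \eqref{eq:r} the actual estimate exceeds the sum by an amount between $0$ and $k\ell^2\cdot2\eta/\ell=2$. Now take a union bound over the $2^{O(\kappa)}$ vertices and rounds.
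\end{proof}

\begin{lemma}\label{lem:load}
Except with negligible probability, all loads are $O(\kappa D)$ whenever step~3 ends. The expected total number of changes is $\kappa^{O(1)}m/k$.
\end{lemma}

\begin{proof}
For $s\le t$, let $\old_{s,t}(v)$ be the sum of $\mu(\omega)\rho_s(\omega)$ over those $\omega\in\Omega_t(v)$ that start in $C_s$. It is at most $\load_t(v)$, with equality for $s=t$. It is non-increasing in $t$, because new terminals and retired edges only remove terms.

Suppose that the conclusion of \cref{lem:tests} holds. Every vertex that remains a non-terminal after the sweep of entry $j$ was discarded during that sweep. Hence
\begin{equation}\label{eq:old}
\old_{t_j,t}(v)\le jD
\end{equation}
at all later moments $t$. This is also true for $j=0$. When step~3 ends, there has been no change since the last push, which proves the first claim.

Now consider a sweep that pushes $b$ at height $j$, and let $P$ be the set of vertices it promotes. Put $s=t_{j-1}$, and call $\load_t(v)-\old_{s,t}(v)$ the \emph{excess} of $v$. By \eqref{eq:old}, a vertex that survives the discarding in a round has excess more than $D/2$.

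Fix a round with probability $p<1$. Let $Q$ be the set after the discarding, $P'\subseteq Q$ the promoted set, and $C'$ the resulting terminal set. Let $V^*$ consist of those $v\in Q$ whose excess with respect to $C'\setminus\{v\}$ is more than $D/2$. We make three observations.
\begin{itemize}
\item Every vertex that survives the next discarding is in $V^*$.
\item Whether $v\in V^*$ does not depend on the coin of $v$. Hence $p\,\E|V^*|=\E|V^*\cap P'|$.
\item For $v\in P'$, this excess is a sum over live excursions for $C'$ that end at $v$. Each term is at most the corresponding term in \cref{lem:foster}: they are equal, since $v\notin C_s$. Different vertices use different terms, and all terms are non-negative. Hence $|V^*\cap P'|\le(2/D)\cdot2I(b+|P|)$.
\end{itemize}
So the next round, with probability $2p$, promotes at most $(8I/D)\,\E[b+|P|]$ vertices in expectation, up to a negligible term for the failure of \cref{lem:tests}. The first round contributes negligibly if the constant in $q_0$ is large.

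Let $B$ be the total number of changes. The pushed values sum to $O(\kappa B)$. Summing over rounds and sweeps, the expected number of promotions is at most $O(\kappa^2I/D)\,\E B+1\le\E B/2+1$. All other changes number $\kappa^{O(1)}m/k$ in expectation, by \cref{prop:expander}. The second claim follows.
\end{proof}

\subsection{Proof of \texorpdfstring{\cref{lem:phase}}{the Shrinking Lemma}}

We exclude the negligible events above, all of which depend only on $\mathcal R$. Let $\mathcal G$ be the event that the number $B$ of changes, and the further time in \cref{lem:tracker}, are at most $\kappa$ times our bounds on their expectations. It also depends only on $\mathcal R$, and it has probability $1-O(1/\kappa)$.

\textbf{Number of operations.}
Condition on $\mathcal R\in\mathcal G$. The first two kinds of edges in $H$ cause $O(B+m/k)$ operations. For an excursion $\omega$ that is live at some execution of step~4, let $t(\omega)$ be the last such moment. Since $\hat r$ is non-decreasing, the expected number of probes that ever put $\omega$ into $H$ is $K\hat r_{t(\omega)}(\omega)\mu(\omega)/2$. Each causes $O(\log(\ell/\eta))=O(\kappa)$ operations. By \eqref{eq:r}, it suffices to bound
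\[
\sum_\omega\mu(\omega)\rho_{t(\omega)}(\omega)+2\eta\sum_\omega\mu(\omega)2^{-\mathrm{class}(\omega)} .
\]
We have $\mu(\omega)2^{-\mathrm{class}(\omega)}\le2\mu(\omega)/w(e_\omega)$, and a probe represents at most $2\ell+2$ excursions over time. So the second term is $O(\eta m\ell)=O(m/k)$.

The first term telescopes over consecutive executions $s<t$ of step~4, starting with $s=t_0$. Its increment is
\[
\sum_\omega\mu(\omega)\big(\rho_t(\omega)-\rho_s(\omega)\mathbf 1[\text{both ends of }\omega\text{ are in }C_s]\big),
\]
summed over the live excursions at $t$. This differs from the sum in \cref{lem:foster} by the terms $\mu\rho_s$ of excursions with exactly one end in $C_s$. If the other end is $v$, then the excursion or its reversal is in $\Omega_s(v)$. Thus, if there are $b$ changes between $s$ and $t$, the increment is at most
\[
2Ib+2\sum_{v\in C_t\setminus C_s}\load_s(v)=O(\kappa Db).
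\]
The expected number of operations is therefore $\kappa^{O(1)}m/k$. One probe causes $O(\kappa\ell)$ operations, and $\kappa^2\ell=O(m/k)$. By a Chernoff bound, the same estimate holds except with negligible probability.

\textbf{Running time and weights.}
Except with negligible probability there are $mk^{O(1)}$ probes and scouts. For one at an edge of class $i$, we list all pairs of its vertices in \cref{lem:tracker} for $F_i$. We reexamine it when one of its vertices becomes a terminal, one of its edges is retired, or the value of one of its pairs changes. This happens $k^{O(1)}$ times.

A priority queue on $\est$ finds the vertices that survive the first discarding of a sweep. Each of them is either promoted in that sweep or has its estimate changed, which pays for its $O(\kappa)$ rounds. So on $\mathcal G$ the total time is $mk^{O(1)}$. The weights are in the required range by \eqref{eq:r}. Hence, given $\mathcal R\in\mathcal G$, the algorithm gives up with negligible probability.

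\textbf{Accuracy.}
Fix a query $v$. The Schur complement $S_0$ of the current network on $C$ consists of the first kind of edges of $H$, the live excursions, and the \emph{long} excursions, which have more than $\ell$ distinct edges. A walk that traverses $\ell$ distinct edges up to its first visit to $C$ has avoided the random edge set on the first $\ell-1$ of them. So the long excursions have expected total mass at most $2mW(1-1/k)^{\ell-1}$. Except with negligible probability over $\mathcal R$, their total weight is at most $\theta/2$.

Let $S_1$ be $S_0$ with the edges of weight $\theta$ added, and let $S$ be $S_1$ without the long excursions. We have $R_{S_1}(v,\bot)\le5mW$. Two applications of \eqref{eq:perturb} give $p_S(v,A)=p(v,A)\pm O(\xi)$. On a grounded function $z$, the long excursions have energy at most $\theta\|z\|_2^2$, so $L_S\succeq L_{S_0}$. Consequently $\hat r(\omega)\ge\rho(\omega)$ is at least the resistance in $S$ between the ends of each live excursion $\omega$.

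Given $\mathcal R$, the network $H$ is thus obtained from $S$ exactly as in \cref{lem:sampling}, after merging parallel sampled edges with equal labels and equal $\hat r$. We may take $Z=(mW/\xi)^{O(1)}$, so $\ln Z=O(\kappa)$. As $K=\kappa^3$,
\[
\E[p_H(v,A)\mid\mathcal R]=(1\pm O(1/\kappa))\,p(v,A)\pm O(\xi)
\]
outside a negligible set of $\mathcal R$. Averaging over all $\mathcal R$ gives the upper bound in \cref{lem:phase}. Averaging over $\mathcal R\in\mathcal G$ gives the lower bound. \qed

\section{Efficient Sampling in Undirected Graphs}\label{sec:final}

\thmmain*

\begin{proof}
We restart, reinserting the current edges, when the number of operations since the last restart reaches the number of edges present at that restart. So it suffices to process $m=O(n^c)$ operations on an initially empty network in total time $m\,\tau(n,\alpha)$. Let
\[
\xi=n^{-c-3},\qquad\kappa=\Theta\Big(\frac{\log^2n}{\alpha}\Big),\qquad k=\Big\lceil\kappa^{c_0}e^{\sqrt{\ln n\ln\kappa}}\Big\rceil,
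\]
with a large constant in $\kappa$. If $m<k^{c_0}$, we answer each query exactly by solving a linear system. Otherwise we divide the operations into at most $2k$ phases of length at most $m/k$. In each phase we apply \cref{lem:phase} to the current network and pass its output to a new recursive instance. If the algorithm gives up, we answer \textsf{fail} for the rest of the phase. The output does not depend on the answers of the recursive instance, so that instance faces an oblivious sequence.

The depth is $q=O(\sqrt{\ln n/\ln\kappa})$. Each level multiplies $W$ by $n^{O(1)}$, so $\log W=O(\log^2n)$ and \eqref{eq:params} holds throughout. The total time satisfies
\[
T(m)\le2k\big(mk^{c_0}+T(\kappa^{c_0}m/k)\big),
\]
which gives $T(m)\le mk^{O(1)}(2\kappa^{c_0})^q=m\,\tau(n,\alpha)$.

A query belongs to one phase at each level. By induction on the depth, its answer lies in $A$ with probability $(1\pm O(q/\kappa))\,p(v,A)\pm O(q\xi)$. The relative error is at most $\alpha/4$. Taking $A$ to be all labels shows that \textsf{fail} has probability at most $\alpha/4+O(q\xi)$. Finally, we run $O(\log n)$ independent copies and return the first answer other than \textsf{fail}, or an arbitrary label if there is none.
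\end{proof}

\thmpr*

\begin{proof}
A walk at an isolated vertex stays there, so assume that the start is not isolated. Put $\lambda=\eps/(1-\eps)$. Form a network by joining each non-isolated vertex $v$ to $\bot$ with an edge of weight $\lambda d(v)$ and label $v$. Then $p(s,\{v\})=\pi^s_v$, and a graph update causes $O(1)$ network updates. We maintain this network for each of the $O(\log n)$ powers of two $\lambda'\in[n^{-c},2]$.

Let $P$ be the transition matrix of the graph. The rows of $\Pi_\lambda=\lambda((1+\lambda)I-P)^{-1}$ are the vectors $\pi^s$. For $\lambda'\in[\lambda,2\lambda)$ and $\gamma=\lambda/\lambda'>1/2$, we have
\[
\Pi_\lambda=\sum_{j\ge1}\gamma(1-\gamma)^{j-1}\Pi_{\lambda'}^j .
\]
So we sample $j$ from this geometric distribution, truncated at $J=\Theta(\log n)$, and make $j$ successive queries for $\lambda'$, each from the previous answer. The $i$-th of these queries always goes to the $i$-th of $J$ independent copies of \cref{thm:main}. The input of a copy then depends only on earlier copies.

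We run the copies with accuracy $\alpha/(8J)$ and a larger constant in place of $c$. The result equals $v$ with probability $(1\pm\alpha/2)\pi^s_v\pm n^{-2c-3}$. For PageRank we choose $s$ uniformly at random. Since $\pi_v\ge\eps/n\ge n^{-c-1}$, the additive term is at most $\alpha\pi_v/2$.
\end{proof}

\corest*

\begin{proof}
Averaging over $O(\alpha^{-2}\log n)$ independent copies estimates the expectation of any $[0,1]$-valued function of the answer within $\pm\alpha$. The extra factor is absorbed in $\tau(n,\alpha)$. This proves (a).

For (b), reversibility gives $\pi_v=\frac{d(v)}n\sum_u\pi^v_u/d(u)$. We estimate the expectation of $d_{\min}/d(X)$ for $X$ drawn from $\pi^v$.

For (c), temporarily join $t$ to $\bot$ with weight $B=n^{2c+4}$, and join $s$ to $\bot$ with weight $w$. The walk from $s$ enters $\bot$ from $t$ with probability $1/(1+w(R(s,t)+1/B))$. We estimate this within $\pm\alpha/100$ for every power of two $w$ in a polynomial range. If $s$ and $t$ are connected, some estimate lies in $[1/3,2/3]$, and any such estimate determines $R(s,t)$ within a factor $1\pm\alpha$.
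\end{proof}

\end{document}
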